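# ON ADAPTIVE FEM WITHOUT NESTED MESHES: OPTIMALITY OF DELAUNAY REFINEMENT AND OF REMESHING

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many adaptive finite element codes do not bisect elements. They insert nodes into a Delaunay triangulation, or they generate a new mesh in each step. The discrete spaces are then not nested, and the existing optimality theory does not apply. We consider the Poisson problem in any dimension $d\ge2$ and with any polynomial degree. We prove that the standard adaptive loop converges linearly and is optimal under three geometric conditions on the meshes, none of which involves a hierarchy. Optimality holds mesh by mesh and against all shape-regular triangulations of the domain. The conditions are verified for Ruppert's Delaunay refinement on arbitrary Lipschitz polygons and for complete remeshing with any quality mesh generator. This frees the theory of Binev, Dahmen & DeVore (Numer. Math. **97**, 2004) and Stevenson (Found. Comput. Math. **7**, 2007) from bisection. It also shows that the attainable rates depend neither on the initial mesh nor on the refinement rule.

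## 1. Introduction

The theory of optimal adaptive finite element methods [2, 3, 4, 9, 24] is built on a hierarchy of meshes, obtained from an initial mesh $\mathcal T_0$ by subdivision. This hierarchy enters three times. First, the discrete spaces are nested, so that the Galerkin solutions satisfy

$$\|\nabla(u-U_{\ell+1})\|^2=\|\nabla(u-U_\ell)\|^2-\|\nabla(U_{\ell+1}-U_\ell)\|^2. \tag{1}$$

This identity drives the proof of linear convergence. Second, the adaptive mesh $\mathcal T_\ell$ and a competing mesh $\mathcal T_\star$ have a common refinement with

$$\#(\mathcal T_\ell\oplus\mathcal T_\star)\le\#\mathcal T_\ell+\#\mathcal T_\star-\#\mathcal T_0. \tag{2}$$

For this reason, only competitors from the same hierarchy are admitted. Third, the sets $\mathcal M_j$ of marked elements control the size of the mesh through the closure estimate

$$\#\mathcal T_\ell-\#\mathcal T_0\le C\sum_{j=0}^{\ell-1}\#\mathcal M_j. \tag{3}$$

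Much work has gone into weakening the assumptions behind (3). For newest vertex bisection (NVB), it was proved in [2, 25] under a compatibility condition on $\mathcal T_0$. Karkulik, Pavlicek, and Praetorius [14] removed this condition in 2D, and Diening, Gehring, and Storn [7] treated arbitrary initial meshes in $\mathbb R^d$. Recent results concern geometry-independent constants [10], planar longest-edge bisection [15], and Bänsch-type algorithms [16]. All of these works deal with bisection.

A large part of computational practice proceeds differently. Delaunay refinement [20, 23] inserts circumcenters and reconnects the nodes. Adaptive remeshing [19, 29] turns the error indicators into a target mesh size and calls a mesh generator, so that consecutive meshes need not share a single element. In both cases, (1) and (2) are lost, and a refinement step may increase the error. Convergence has been analyzed for red-green refinement [28], where the spaces are not nested but a hierarchy remains in the background. For Delaunay refinement and for remeshing, we know of no proof of linear convergence or of optimal rates.

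This work provides such proofs. We only ask that the meshes are shape regular, that their local size agrees up to a constant factor with the size requested by the markings, and that marking makes progress. Then the error estimator $\eta_\ell$ converges linearly, and *every* shape-regular mesh $\mathcal T_\star$ of the domain satisfies

$$\eta_\ell\le C\,\eta_\star\qquad\text{as soon as}\qquad\#\mathcal T_\ell>C\,(\#\mathcal T_0+\#\mathcal T_\star). \tag{4}$$

The proof never compares two discrete solutions. Instead, we attach to each dyadic cube $Q$ a number $\beta(Q)$ which depends only on the exact solution. On any shape-regular mesh, the squared estimator is equivalent to the sum of $\beta(Q)^2$ over the cubes that are smaller than the local mesh size. Moreover, up to an arbitrarily small remainder, the indicators on any set of elements are controlled by the cubes of similar position and similar size. The dyadic cubes thus take the place of the missing hierarchy.

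**Outline.** Section 2 formulates the algorithms, states the main results, and relates them to earlier work. Section 3 contains notation and auxiliary results. The closure estimate is proved in Section 4, linear convergence in Section 5, and optimality in Section 6. Section 7 verifies our assumptions for Delaunay refinement and for remeshing.

We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. Unless stated otherwise, $C$ depends only on the quantities $\Omega$, $k$, $\gamma$, and $C_{\rm size}$ introduced below.

## 2. Adaptive Algorithm & Main Results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. A ***mesh*** $\mathcal T_\star$ is a finite conforming partition of $\overline\Omega$ into compact simplices, and $\mathcal N_\star$ is its set of nodes. A simplex $T$ has diameter $h_T$ and barycenter $x_T$. The mesh is ***$\gamma$-shape regular*** if $h_T^d\le\gamma|T|$ for all $T\in\mathcal T_\star$. The patch $\omega_T$ consists of the elements that intersect $T$. We identify sets of elements with their unions. The norm of $L_2(X)$ is $\|\cdot\|_X$, and the index is dropped for $X=\Omega$.

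**2.1. Model problem and adaptive algorithm.** Given $f\in L_2(\Omega)$, let $u\in H^1_0(\Omega)$ solve

$$(\nabla u,\nabla v)=(f,v)\quad\text{for all }v\in H^1_0(\Omega). \tag{5}$$

Fix $k\ge1$, and let $\mathbb P_k$ denote the polynomials of degree at most $k$. Let $U_\star$ be the Galerkin solution in the space $\mathcal S^k_0(\mathcal T_\star)\subset H^1_0(\Omega)$ of continuous piecewise polynomials of degree at most $k$. We use the residual indicators

$$\eta_\star(T)^2:=h_T^2\|f+\Delta U_\star\|_T^2+h_T\|[\partial_nU_\star]\|_{\partial T\cap\Omega}^2+{\rm osc}_\star(T)^2,\qquad{\rm osc}_\star(T):=h_T\min_{q\in\mathbb P_{k-1}}\|f-q\|_{\omega_T}. \tag{6}$$

For $\mathcal U\subseteq\mathcal T_\star$, set $\eta_\star(\mathcal U)^2:=\sum_{T\in\mathcal U}\eta_\star(T)^2$ and $\eta_\star:=\eta_\star(\mathcal T_\star)$. The same convention applies to all other local quantities. The estimator is equivalent to the total error [27]:

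$$\eta_\star\simeq\|\nabla(u-U_\star)\|+{\rm osc}_\star. \tag{7}$$

The oscillations are taken on patches because a competing mesh might otherwise profit from being aligned with jumps of $f$. For $k=1$, they can be omitted from (6), see Remark 19.

**Algorithm 1.** INPUT: *initial mesh $\mathcal T_0$, parameters $0<\theta<1$ and $C_{\rm mark}\ge1$. For $\ell=0,1,2,\dots$, do:*

(i) *Compute $U_\ell$ and the indicators $\eta_\ell(T)$.*

(ii) *Choose a set $\mathcal M_\ell\subseteq\mathcal T_\ell$, of minimal cardinality up to the factor $C_{\rm mark}$, which satisfies Dörfler's criterion* [12]

$$\theta\,\eta_\ell^2\le\eta_\ell(\mathcal M_\ell)^2. \tag{8}$$

(iii) *Generate a new mesh $\mathcal T_{\ell+1}$.*

**2.2. Admissible mesh-refinement.** The mesh size requested before step $\ell$ is described by

$$g_\ell(x):=\min\big\{h_T+|x-x_T|\,:\,T\in\mathcal T_0\cup\mathcal M_0\cup\dots\cup\mathcal M_{\ell-1}\big\},\qquad x\in\mathbb R^d. \tag{9}$$

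These functions are positive and $1$-Lipschitz, and $g_{\ell+1}\le g_\ell$.

**Definition 2.** *A sequence of meshes $\mathcal T_\ell$ with subsets $\mathcal M_\ell\subseteq\mathcal T_\ell$ is **admissible** if there are constants $\gamma,C_{\rm size},C_{\rm rep}\ge1$ with the following properties:*

(R1) *All meshes $\mathcal T_\ell$ are $\gamma$-shape regular.*

(R2) *$C_{\rm size}^{-1}h_T\le g_\ell(x)\le C_{\rm size}h_T$ for all $\ell$ and all $x\in T\in\mathcal T_\ell$.*

(R3) *For each $x\in\mathbb R^d$ and $r>0$, there are at most $C_{\rm rep}$ indices $\ell$ for which $\mathcal M_\ell$ contains an element $T$ with $r\le h_T<2r$ and $|x_T-x|\le r$.*

Condition (R2) excludes both needless refinement and substantial coarsening. Condition (R3) says that repeated marking at one place eventually yields smaller elements there. The meshes $\mathcal T_\ell$ and $\mathcal T_{\ell+1}$ may differ everywhere, even far from the marked elements.

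**2.3. Delaunay refinement.** Let $d=2$, and let $\mathcal N\subset\overline\Omega$ be a finite set of nodes which contains the corners of $\Omega$. The nodes divide $\partial\Omega$ into *segments*. A point *encroaches* a segment $S$ if it lies in the closed disc with diameter $S$ and is not an endpoint of $S$. A mesh is a *Delaunay mesh* if the open circumdiscs of its triangles contain no nodes. We denote the circumcenter and the circumradius of $T$ by $c_T$ and $r_T$. If no node encroaches a segment, then there is a Delaunay mesh with node set $\mathcal N$, and the circumcenters of any such mesh lie in $\overline\Omega$, see [20] and [23, Lemma 1].

A corner of $\Omega$ is *sharp* if its interior or exterior angle is less than $\pi/2$. Let $\alpha$ be the smallest of these acute angles, and let $\alpha:=\pi/2$ if there is no sharp corner. We fix a quality threshold $\tau>\sqrt2/\sin\alpha$ and start from a mesh of the following kind:

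(D) $\mathcal T_0$ is a Delaunay mesh in which no node encroaches a segment. At each sharp corner, the two boundary edges have equal length. No boundary edge joins two sharp corners.

Every Lipschitz polygon has such a mesh, see Section 7. The refinement routine is Ruppert's algorithm [20], with marked triangles treated like badly shaped ones.

**Algorithm 3.** INPUT: *mesh $\mathcal T_\ell$ and marked elements $\mathcal M_\ell$.* OUTPUT: *mesh $\mathcal T_{\ell+1}$.*

(o) *Set $\mathcal N:=\mathcal N_\ell$.*

(i) *While some node encroaches some segment, add the midpoint of that segment to $\mathcal N$.*

(ii) *Let $\mathcal T$ be a Delaunay mesh for $\mathcal N$. Call a triangle $T$ pending if $T\in\mathcal M_\ell$ and its open circumdisc contains no node, or if $T\in\mathcal T$ and $r_T$ exceeds $\tau$ times its shortest edge length. If no triangle is pending, return $\mathcal T_{\ell+1}:=\mathcal T$.*

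(iii) *Select a pending triangle $T$. If $c_T$ encroaches a segment, add the midpoint of one such segment to $\mathcal N$. Otherwise, add $c_T$. Go to* (i).

**2.4. Remeshing.** Let $d\ge2$. A ***quality mesh generator*** is any routine `generate` which, for each $1$-Lipschitz function $\sigma:\overline\Omega\to(0,\operatorname{diam}\Omega]$, returns a $\gamma$-shape regular mesh with $C_{\rm gen}^{-1}h_T\le\sigma\le C_{\rm gen}h_T$ on each element $T$. Here, $\gamma$ and $C_{\rm gen}$ are independent of $\sigma$. Such generators exist for every $\Omega$, see Remark 21. Nothing else is assumed. In particular, the generator may smooth the mesh, flip edges, or make random choices.

Fix a gradation parameter $0<\lambda\le1$ and a $\lambda$-Lipschitz function $\sigma_0:\overline\Omega\to(0,\operatorname{diam}\Omega]$, e.g., a constant. Let $\mathcal T_0:=\texttt{generate}(\sigma_0)$.

**Algorithm 4.** INPUT: *target size $\sigma_\ell$ and marked elements $\mathcal M_\ell$.* OUTPUT: *$\sigma_{\ell+1}$ and $\mathcal T_{\ell+1}$.*

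(i) *Halve the target size at the marked elements:*

$$\sigma_{\ell+1}(x):=\min\Big\{\sigma_\ell(x),\ \min_{T\in\mathcal M_\ell}\big(\tfrac12\sigma_\ell(x_T)+\lambda|x-x_T|\big)\Big\}. \tag{10}$$

(ii) *Discard $\mathcal T_\ell$ and set $\mathcal T_{\ell+1}:=\texttt{generate}(\sigma_{\ell+1})$.*

**2.5. Statement and discussion of main results.** We begin with the substitute for (3).

**Theorem 5** (Closure estimate)**.** *Every sequence with* (R1)–(R2) *satisfies*

$$\#\mathcal T_\ell\le C_1\Big(\#\mathcal T_0+\sum_{j=0}^{\ell-1}\#\mathcal M_j\Big)\quad\text{and}\quad\#\mathcal T_{\ell+1}\le C_1\#\mathcal T_\ell\quad\text{for all }\ell\in\mathbb N_0. \tag{11}$$

*The constant $C_1\ge1$ depends only on $d$, $\gamma$, and $C_{\rm size}$.*

Since remeshing may change the number of elements by a fixed factor, $\#\mathcal T_0$ cannot be moved to the left-hand side as in (3). The short proof transfers an idea from computational geometry to adaptive marking, namely the bounds for well-paced point sets of Miller, Phillips, and Sheehy [18, 22].

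The next two theorems are the main contribution of this work.

**Theorem 6** (Linear convergence)**.** *Suppose that the sequence generated by Algorithm 1 is admissible. Then*

$$\eta_{\ell+n}\le C_2\,q_{\rm lin}^{\,n}\,\eta_\ell\quad\text{for all }\ell,n\in\mathbb N_0. \tag{12}$$

*The constants $C_2\ge1$ and $0<q_{\rm lin}<1$ depend only on $\Omega$, $k$, $\theta$, and the constants in* (R1)–(R3).

For nested meshes, (12) follows from (1) together with stability and reduction of the estimator [3, 4]. That argument needs the differences $\|\nabla(U_{\ell+1}-U_\ell)\|^2$ to be paid for by a decrease of the error. Here, $U_{\ell+1}-U_\ell$ can be as large as the error without any such gain.

**Theorem 7** (Optimality among all shape-regular meshes)**.** *Suppose that the sequence generated by Algorithm 1 is admissible. Then every $\gamma$-shape regular mesh $\mathcal T_\star$ of $\Omega$ and every $\ell\in\mathbb N_0$ satisfy*

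$$\#\mathcal T_\ell>C_3\,(\#\mathcal T_0+\#\mathcal T_\star)\quad\Longrightarrow\quad\eta_\ell\le C_4\,\eta_\star. \tag{13}$$

*The constants $C_3,C_4\ge1$ depend only on $\Omega$, $k$, $\theta$, $C_{\rm mark}$, and the constants in* (R1)–(R3). *By* (7)*, the same statement holds for the total error.*

Since (R1) persists when $\gamma$ is enlarged, the competitors may obey any fixed shape regularity bound. Rate optimality within an NVB hierarchy is due to [2] for an algorithm with coarsening, and to [4, 24] for the standard loop with small $\theta$. Diening and Storn [9] recently reached all $\theta<1$. An estimate of the stronger type (13), called instance optimality, was obtained by Diening, Kreuzer, and Stevenson [8] for a modified maximum marking with $d=2$ and $k=1$. In all these works, both the adaptive meshes and their competitors are NVB refinements of $\mathcal T_0$.

**Theorem 8** (Admissibility of Delaunay refinement and remeshing)**.** *Let the sets $\mathcal M_\ell\subseteq\mathcal T_\ell$ be arbitrary.*

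(i) *If $\mathcal T_0$ satisfies* (D)*, then each call of Algorithm 3 terminates, and the resulting sequence is admissible. The constants depend only on $\Omega$, $\tau$, and the shape regularity of $\mathcal T_0$.*

(ii) *The sequence generated by Algorithm 4 is admissible. The constants depend only on $\Omega$, $\gamma$, $C_{\rm gen}$, and $\lambda$.*

*Hence, Theorems 5–7 apply to both strategies.*

The proof of (i) adapts Ruppert's analysis of insertion radii [20, 23] to an unbounded number of marking steps. Sharp corners are handled by his device of concentric shells, see also [17].

To express the consequences for convergence rates, let $E_N$ be the infimum of $\eta_\star$ over all $\gamma$-shape regular meshes of $\Omega$ with at most $N$ elements.

**Corollary 9.** *Under the assumptions of Theorem 7, the following statements are equivalent for each $s>0$:*

$${\rm(a)}\ \ E_N=\mathcal O(N^{-s}),\qquad{\rm(b)}\ \ \eta_\ell=\mathcal O\big((\#\mathcal T_\ell)^{-s}\big),\qquad{\rm(c)}\ \ \eta_\ell=\mathcal O\Big(\Big(\sum_{j=0}^\ell\#\mathcal T_j\Big)^{-s}\Big).$$

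Statement (a) does not refer to the algorithm. Thus, all admissible strategies, NVB among them (Remark 21), achieve the same rates from all of their initial meshes. By (c), these rates persist if one counts the elements of all discarded meshes as well.

**Remark 10.** *We treat only the Poisson problem with exact solves, and we make no claim about anisotropic meshes. Plain Delaunay refinement in 3D can produce slivers and thus violate* (R1)*. Delaunay-based methods for $d\ge3$ are covered through Algorithm 4, provided that they meet the guarantee of Section 2.4.*

## 3. Preliminaries

**3.1. Notation & abbreviations.** Let $\mathcal T$ be a $\gamma$-shape regular mesh. We drop the index of all associated quantities.

- For $\mathcal U\subseteq\mathcal T$, let $\omega(\mathcal U):=\bigcup_{T\in\mathcal U}\omega_T$. Multiplication by the characteristic function of $\mathcal U$ is denoted by $1_{\mathcal U}$.
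- Balls are open. If $B$ is a ball or a cube, $aB$ is its concentric dilate by the factor $a$.
- A ***size function*** for $\mathcal T$ is a $1$-Lipschitz function $g:\mathbb R^d\to(0,\infty)$ with $C_{\rm size}^{-1}h_T\le g\le C_{\rm size}h_T$ on each $T\in\mathcal T$.
- $\mathcal Q$ is the set of closed ***dyadic cubes*** $Q$ which intersect $\overline\Omega$ and have side length $h_Q\le\operatorname{diam}\Omega$. For each of them, we fix a point $x_Q\in Q\cap\overline\Omega$ and set $\omega_Q:=\Omega\cap5Q$.
- For simplices or cubes $X,Y$, the quantity
$$\varrho(X,Y):=\frac{\max\{h_X,h_Y\}+|x_X-x_Y|}{\min\{h_X,h_Y\}}\ge1 \tag{14}$$
is large if they differ in position or in size. For sets of simplices or cubes, $\varrho$ denotes the infimum over all pairs, with $\inf\emptyset=\infty$.
- The seminorm of $H^{1/4}(X)$ is given by $|G|_X^2:=\int_X\int_X|G(x)-G(y)|^2|x-y|^{-d-1/2}\,dx\,dy$.

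If $(\operatorname{diam}X)^d\lesssim|X|$, Jensen's inequality yields

$$\min_{a\in\mathbb R^d}\|G-a\|_X^2\lesssim(\operatorname{diam}X)^{1/2}\,|G|_X^2. \tag{15}$$

Subsets $X_i\subseteq X$ with bounded overlap satisfy $\sum_i|G|_{X_i}^2\lesssim|G|_X^2$. On $\mathbb P_k$, the $L_2$-norms over two sets are equivalent if both sets contain balls of radius $\gtrsim h$ and lie in a common ball of radius $\lesssim h$.

We use three properties of bounded Lipschitz domains.

(L1) Let $0<r\le\operatorname{diam}\Omega$. For $x\in\overline\Omega$, the set $B(x,r)\cap\Omega$ contains a ball of radius $\gtrsim r$. For $x\in\partial\Omega$, so does $B(x,r)\setminus\Omega$.

(L2) Functions $\varphi\in W^{1,\infty}(\Omega)$ satisfy $|\varphi(x)-\varphi(y)|\lesssim\|\nabla\varphi\|_{L_\infty(\Omega)}|x-y|$ on $\overline\Omega$.

(L3) If $w\in H^1_0(\Omega)$ and $|(\nabla w,\nabla v)|\le\Lambda\|v\|_{H^{3/4}(\mathbb R^d)}$ for all $v\in C_c^\infty(\Omega)$, then $\|w\|_{H^{5/4}(\Omega)}\lesssim\Lambda$, see [13, Theorem 0.5].

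**3.2. Auxiliary results for shape-regular meshes.**

**Lemma 11.** *With constants which depend only on $\Omega$ and $\gamma$, the following holds.*

(i) *$\#\omega_T\lesssim1$. Each $T'\in\omega_T$ satisfies $h_{T'}\simeq h_T$ and is joined to $T$ by a chain in $\omega_T$ in which consecutive elements share a facet.*

(ii) *There is $0<c_0\le1$ such that $\operatorname{dist}(S,S')\ge c_0h_T$ whenever $S\subseteq T$ and $S'$ are disjoint subsimplices of the mesh, of any dimensions $0,\dots,d$.*

(iii) *The function $g_{\mathcal T}(x):=\min_{T'\in\mathcal T}(h_{T'}+|x-x_{T'}|)$ satisfies $g_{\mathcal T}\simeq h_T$ on each $T\in\mathcal T$.*

*Proof.* Statement (i) is standard. The solid angles are bounded from below, the elements at a node are connected through facets because $\Omega$ is Lipschitz, and elements with a common facet have comparable size.

For (ii), let $\varphi$ be the sum of the hat functions of the vertices of $S$. Then $\varphi=1$ on $S$, $\varphi=0$ on $S'$, and $|\nabla\varphi|\lesssim h_T^{-1}$. Now apply (L2).

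For (iii), let $x\in T$. Clearly, $g_{\mathcal T}(x)\le2h_T$. Each $T'$ either intersects $T$, so that $h_{T'}\gtrsim h_T$, or satisfies $|x-x_{T'}|\ge c_0h_T$. □

We enlarge $C_{\rm size}$, if necessary, so that $g_{\mathcal T}$ is a size function for every $\gamma$-shape regular mesh $\mathcal T$.

**Lemma 12.** (i) *$\varrho(X,Z)\le2\,\varrho(X,Y)\,\varrho(Y,Z)$.*

(ii) *For given $X$ and $R\ge1$, the number of $Y\in\mathcal T\cup\mathcal Q$ with $\varrho(X,Y)\le R$ is $\lesssim R^{2d}$.*

(iii) *There are constants $R_0,c_1>0$ such that all $T,T'\in\mathcal T$ with $\varrho(T,T')>R_0$ satisfy*
$$\operatorname{dist}(\omega_T,\omega_{T'})\ge c_1\,\varrho(T,T')\min\{h_T,h_{T'}\}.$$

*Proof.* (i) Let $R=\varrho(X,Y)$ and $R'=\varrho(Y,Z)$. The numerator of $\varrho(X,Z)$ is at most $R\min\{h_X,h_Y\}+R'\min\{h_Y,h_Z\}$. Since $h_Y\le R'h_Z$ and $h_Y\le Rh_X$, both terms are at most $RR'\min\{h_X,h_Z\}$.

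(ii) All such $Y$ satisfy $h_Y\ge h_X/R$ and lie in a ball of radius $\lesssim Rh_X$. Compare volumes. For cubes, do so for each side length and sum the geometric series.

(iii) If the patches intersect, then $\varrho(T,T')\lesssim1$. Otherwise, Lemma 11 shows that their distance is $\gtrsim\max\{h_T,h_{T'}\}$. It is then also $\gtrsim|x_T-x_{T'}|$. □

**3.3. Auxiliary results for the Poisson problem.** We equip $H^1_0(\Omega)$ with the scalar product $(\nabla\cdot,\nabla\cdot)$. The Scott–Zhang projection $J:H^1_0(\Omega)\to\mathcal S^k_0(\mathcal T)$ from [21] satisfies

$$\|\nabla(v-Jv)\|_T\lesssim\min_{p\in\mathbb P_k}\|\nabla(v-p)\|_{\omega_T}. \tag{16}$$

No boundary condition is imposed on $p$, since $J$ is the restriction of a locally $H^1$-stable operator on $H^1(\Omega)$ which reproduces $\mathbb P_k$; see also [26].

The error $e:=u-U$ satisfies

$$(\nabla e,\nabla v)=\sum_{T\in\mathcal T}\int_T(f+\Delta U)\,v-\sum_E\int_E[\partial_nU]\,v\quad\text{for all }v\in H^1_0(\Omega), \tag{17}$$

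where $E$ runs through the interior facets. Let $b_T$ be the orthogonal projection of $e$ onto the subspace of those $v\in H^1_0(\Omega)$ which vanish outside $\omega_T$. This subspace contains the element and facet bubble functions used in the usual efficiency proof. Hence, the standard a posteriori estimates [27, Chapter 1] take the form

$$\|\nabla e\|\lesssim\eta\qquad\text{and}\qquad\eta(T)\lesssim\|\nabla b_T\|+{\rm osc}(T). \tag{18}$$

Finally, we need a local and scale-invariant version of (L3).

**Lemma 13.** *Let $B=B(y,r)$ with $y\in\overline\Omega$ and $r\le\operatorname{diam}\Omega$. Let $E_1,\dots,E_n\subset\overline\Omega$ be $(d-1)$-simplices, $\psi_i\in L_2(E_i)$, and $\psi\in L_2(\Omega)$. Suppose that $w\in H^1_0(\Omega)$ satisfies $(\nabla w,\nabla v)=(\psi,v)+\sum_i\int_{E_i}\psi_iv$ for all $v\in H^1_0(\Omega)$ which vanish outside $2B$. Then*

$$r^{1/4}|\nabla w|_{B\cap\Omega}\lesssim\|\nabla w\|_{3B\cap\Omega}+r\|\psi\|_{2B\cap\Omega}+r^{1/2}\sum_i\|\psi_i\|_{E_i}. \tag{19}$$

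*Proof.* Let $a$ be the mean of $w$ over $2B$ if $2B\subseteq\Omega$, and let $a:=0$ otherwise. In the second case, (L1) shows that the zero extension of $w$ vanishes on a ball of radius $\gtrsim r$ inside $3B$. In both cases, Poincaré's inequality gives $\|w-a\|_{2B\cap\Omega}\lesssim r\|\nabla w\|_{3B\cap\Omega}$.

Choose $\chi\in C_c^\infty(2B)$ with $\chi=1$ on $B$ and $|\nabla^j\chi|\lesssim r^{-j}$ for $j\le2$. Then $\widetilde w:=\chi(w-a)$ belongs to $H^1_0(\Omega)$, and all $v\in C_c^\infty(\Omega)$ satisfy

$$(\nabla\widetilde w,\nabla v)=\big(\chi\psi-2\nabla\chi\cdot\nabla w-(w-a)\Delta\chi,\,v\big)+\sum_i\int_{E_i}\chi\psi_iv.$$

Hölder's inequality, the Sobolev embeddings, and the trace theorem for hyperplanes yield

$$\|v\|_{2B}\lesssim r^{3/4}\|v\|_{H^{3/4}(\mathbb R^d)}\qquad\text{and}\qquad\|v\|_{E_i\cap2B}\lesssim r^{1/4}\|v\|_{H^{3/4}(\mathbb R^d)}.$$

Thus, (L3) applies to $\widetilde w$, where $\Lambda$ is a constant multiple of $r^{-1/4}$ times the right-hand side of (19). Since $\nabla\widetilde w=\nabla w$ on $B\cap\Omega$, the claim follows. □

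## 4. Proof of Theorem 5 (Closure Estimate)

By (R1)–(R2), each element contributes $\simeq1$ to $I_j:=\int_\Omega g_j^{-d}\,dx$. Hence, $I_j\simeq\#\mathcal T_j$. For $T\in\mathcal M_j$, (R2) and Lipschitz continuity give

$$g_j(x)\le C_{\rm size}h_T+|x-x_T|\quad\text{for all }x\in\mathbb R^d.$$

In particular, $g_j\le C_{\rm size}\,g_{j+1}$, which proves the second estimate in (11). At each point, $g_{j+1}$ equals either $g_j$ or one of the new functions in (9). Therefore,

$$g_{j+1}(x)^{-d}-g_j(x)^{-d}\le\sum_{T\in\mathcal M_j}\Big[(h_T+|x-x_T|)^{-d}-(C_{\rm size}h_T+|x-x_T|)^{-d}\Big].$$

Each bracket is nonnegative and decays like $|x|^{-d-1}$. Its integral over $\mathbb R^d$ is thus finite and, by scaling, independent of $T$. We obtain $I_{j+1}-I_j\lesssim\#\mathcal M_j$, and summation over $j$ proves the first estimate in (11). □

## 5. Proof of Theorem 6 (Linear Convergence)

We measure the smoothness of the solution by local polynomial approximation on dyadic cubes, as is customary in the theory of Besov spaces [6]. For $Q\in\mathcal Q$, let

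$$\beta(Q)^2:=\min_{p\in\mathbb P_k}\|\nabla(u-p)\|_{\omega_Q}^2+h_Q^2\min_{q\in\mathbb P_{k-1}}\|f-q\|_{\omega_Q}^2. \tag{20}$$

These numbers do not depend on any mesh. Let $\mathcal T$ be a $\gamma$-shape regular mesh with size function $g$. The ***unresolved cubes*** are

$$\mathcal Q(g):=\{Q\in\mathcal Q\,:\,h_Q\le\kappa\,g(x_Q)\},\qquad\text{where }\kappa:=\frac{c_0}{32\sqrt d\,C_{\rm size}}. \tag{21}$$

The proofs of Theorems 6 and 7 rest on the following two propositions.

**Proposition 14** (Mesh-free form of the estimator)**.** *It holds that*

$$\eta\simeq\beta(\mathcal Q(g))\qquad\text{and}\qquad\#(\mathcal Q\setminus\mathcal Q(g))\lesssim\#\mathcal T. \tag{22}$$

**Proposition 15** (Localization)**.** *For each $\varepsilon>0$, there are constants $R,C_\varepsilon\ge1$ such that all $\mathcal U\subseteq\mathcal T$ satisfy*

$$\eta(\mathcal U)^2\le\varepsilon\,\eta^2+C_\varepsilon\sum_{Q\in\mathcal Q(g),\ \varrho(Q,\mathcal U)\le R}\beta(Q)^2. \tag{23}$$

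*They depend only on $\varepsilon$, $\Omega$, $k$, $\gamma$, and $C_{\rm size}$.*

Proposition 15 limits the pollution effect in position and in scale. It is related to the estimator concentration of [9], which bounds the *number* of elements that carry most of the estimator, for a pair of nested meshes. Here, we need to know *where* these elements are, and no refinement of $\mathcal T$ is involved.

**5.1. Mesh-free form of the estimator.** Define $\xi(T)^2:=\min_{p\in\mathbb P_k}\|\nabla(u-p)\|_{\omega_T}^2+{\rm osc}(T)^2$.

**Lemma 16.** *For each $T\in\mathcal T$, there is a set $\mathcal Q_T\subseteq\mathcal Q(g)$ with $\xi(T)\lesssim\beta(\mathcal Q_T)$ and $\varrho(Q,T)\lesssim1$ for all $Q\in\mathcal Q_T$. Each cube belongs to a bounded number of the sets $\mathcal Q_T$.*

*Proof.* Let $t\simeq h_T$ be the largest power of two with $t\le\frac\kappa2\min_{\omega_T}g$. Let $\mathcal Q_T$ consist of the dyadic cubes of side length $t$ which intersect $\omega_T$. They satisfy $g(x_Q)\ge\min_{\omega_T}g-\sqrt d\,t\ge\frac12\min_{\omega_T}g$ and hence belong to $\mathcal Q(g)$. Clearly, $\varrho(Q,T)\lesssim1$. Lemma 12 (ii) gives $\#\mathcal Q_T\lesssim1$ as well as the last claim.

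Let $p_Q$ and $q_Q$ be the minimizers in (20). If $Q,Q'\in\mathcal Q_T$ intersect, then $\omega_Q\cap\omega_{Q'}\supseteq B(x_Q,t)\cap\Omega$ contains a ball of radius $\gtrsim t$. Equivalence of norms for polynomials shows

$$\|\nabla(p_Q-p_{Q'})\|_{\omega_T}+h_T\|q_Q-q_{Q'}\|_{\omega_T}\lesssim\beta(Q)+\beta(Q').$$

The cubes of $\mathcal Q_T$ cover the connected set $\omega_T$, so any two of them are joined by a chain of intersecting cubes in $\mathcal Q_T$. Using the polynomials of one fixed cube on all of $\omega_T$, we get $\xi(T)\lesssim\beta(\mathcal Q_T)$. □

The next lemma says that a small residual forces the discrete solution to be close to a single polynomial on a whole patch. This is why the position of the facets does not matter.

**Lemma 17.** *Let $p_T\in\mathbb P_k$ coincide with $U$ on $T$. Then $\|\nabla(U-p_T)\|_{\omega_T}\lesssim\eta(\omega_T)$.*

*Proof.* Let $T',T''\in\omega_T$ share a facet $E$. The polynomial $w:=p_{T'}-p_{T''}$ vanishes on the hyperplane through $E$. We claim that

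$$\|\nabla w\|_{\omega_T}\lesssim h_T\|\Delta w\|_{\omega_T}+h_T^{1/2}\|\partial_nw\|_E. \tag{24}$$

After scaling and a rigid motion, $h_T=1$, and $E$ contains a ball of fixed radius around the origin in the hyperplane $\{x_d=0\}$. By equivalence of norms, it suffices to show that the right-hand side vanishes only for $w=0$. If $w\ne0$ and $w=\partial_nw=0$ on the hyperplane, then $w=x_d^m\,a(x_1,\dots,x_{d-1})+\mathcal O(x_d^{m+1})$ with $m\ge2$ and $a\ne0$. Hence, $\Delta w=m(m-1)x_d^{m-2}a+\mathcal O(x_d^{m-1})\ne0$. This proves (24).

On $E$, we have $|\partial_nw|=|[\partial_nU]|$. With the minimizer $q$ of ${\rm osc}(T)$, it holds that

$$\|\Delta p_{T'}+q\|_{\omega_T}\lesssim\|\Delta p_{T'}+q\|_{T'}\le\|f+\Delta U\|_{T'}+\|f-q\|_{\omega_T},$$

and likewise for $T''$. Thus, (24) gives $\|\nabla w\|_{\omega_T}\lesssim\eta(\omega_T)$. Summation along the chains of Lemma 11 (i) completes the proof. □

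*Proof of Proposition 14.* ● The upper bound follows from (7), Céa's lemma, (16), and Lemma 16:

$$\eta\lesssim\|\nabla(u-Ju)\|+{\rm osc}\lesssim\xi(\mathcal T)\lesssim\beta(\mathcal Q(g)).$$

● For the lower bound, fix $T\in\mathcal T$ and set $r:=c_0h_T/3$. Choose a bounded number of balls $B=B(y,r)$ with $y\in T$ such that the balls $\frac12B$ cover $T$. By Lemma 11 (ii), $3B\cap\Omega\subseteq\omega_T$. If $Q\in\mathcal Q(g)$ and $x_Q\in T$, the choice of $\kappa$ gives $\operatorname{diam}(5Q)<r/2$. Hence, $\omega_Q$ lies in one of the balls $B$.

We write $u-p_T=e+(U-p_T)$. Lemma 13 and (17) show

$$h_T^{1/4}|\nabla e|_{B\cap\Omega}\lesssim\|\nabla e\|_{\omega_T}+\eta(\omega_T).$$

A polynomial $P$ on a simplex $T'$, extended by zero, belongs to $H^{1/4}(\mathbb R^d)$, and scaling gives $h_{T'}^{1/4}|1_{T'}P|_{\mathbb R^d}\lesssim\|P\|_{T'}$. Together with Lemma 17, this yields $h_T^{1/4}|\nabla(U-p_T)|_{B\cap\Omega}\lesssim\eta(\omega_T)$.

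For cubes of one side length $t\lesssim h_T$, the sets $\omega_Q$ have bounded overlap, and $|\omega_Q|\gtrsim t^d$ by (L1). In (20), we take for $p$ the sum of $p_T$ and a linear function, and for $q$ the minimizer of ${\rm osc}(T)$. Then (15) shows

$$\sum_{h_Q=t,\ \omega_Q\subseteq B}\beta(Q)^2\lesssim t^{1/2}|\nabla(u-p_T)|_{B\cap\Omega}^2+\frac{t^2}{h_T^2}\,{\rm osc}(T)^2\lesssim\Big(\frac t{h_T}\Big)^{1/2}\big(\|\nabla e\|_{\omega_T}^2+\eta(\omega_T)^2\big).$$

We sum over the dyadic numbers $t\lesssim h_T$, over the balls $B$, and over $T$. With (18), this gives $\beta(\mathcal Q(g))^2\lesssim\|\nabla e\|^2+\eta^2\lesssim\eta^2$.

● Finally, each $Q\in\mathcal Q\setminus\mathcal Q(g)$ satisfies $g\lesssim h_Q$ on $\omega_Q$. A point lies in a bounded number of sets $\omega_Q$ of each side length. Hence,

$$\#(\mathcal Q\setminus\mathcal Q(g))\lesssim\sum_{Q\in\mathcal Q\setminus\mathcal Q(g)}\int_{\omega_Q}h_Q^{-d}\,dx\lesssim\int_\Omega\ \sum_{t\text{ dyadic},\ t\gtrsim g(x)}t^{-d}\,dx\lesssim\int_\Omega g^{-d}\,dx\simeq\#\mathcal T.\qquad\square$$

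**5.2. Localization.** Consider the operator

$$D:H^1_0(\Omega)\to L_2(\Omega)^d,\qquad Dv:=\nabla(v-Jv),$$

with Hilbert space adjoint $D^*$, and let $A:=DD^*$. By (16), $\|A\|=\|D\|^2\le M$ with a constant $M>1$. We shall approximate the Galerkin error by means of polynomials in $A$. Polynomial approximation of this kind gives decay estimates for inverses of band matrices [5] and for the $L_2$-projection [1, 11]. In our case, $A$ is not local, since $D^*$ contains the inverse Laplacian. It has the following weaker property.

**Lemma 18.** *For $m\in\mathbb N_0$ and $R\ge1$, let $\delta_m(R)$ be the supremum of $\|1_{\mathcal V}A^m1_{\mathcal U}\|$ over all $\gamma$-shape regular meshes $\mathcal T$ and all $\mathcal U,\mathcal V\subseteq\mathcal T$ with $\varrho(\mathcal U,\mathcal V)>R$. Then $\delta_m(R)\to0$ as $R\to\infty$.*

*Proof.* Such sets $\mathcal U$ and $\mathcal V$ have no common element, so $\delta_0(R)=0$.

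● We show $\delta_1(R)\lesssim R^{-1/8}$ for large $R$. For $i\in\mathbb Z$, let $\mathcal U_i:=\{T\in\mathcal U:2^{-i}\le h_T<2^{1-i}\}$, and define $\mathcal V_j$ in the same way. Consider nonempty sets $\mathcal U_i$ and $\mathcal V_j$ with $j\ge i$. By Lemma 12 (iii),

$$\operatorname{dist}\big(\omega(\mathcal U_i),\omega(\mathcal V_j)\big)\ge3r,\qquad\text{where }r:=\frac{c_1}3\,2^{-j}\max\{R,2^{j-i}\}.$$

In particular, $r\le\operatorname{diam}\Omega$. For large $R$, we also have $\operatorname{diam}\omega_T\le r/2$ for all $T\in\mathcal V_j$. Choose a maximal $r/2$-separated subset of $\{x_T:T\in\mathcal V_j\}$, and consider the balls $B$ of radius $r$ around its points. Each patch $\omega_T$ with $T\in\mathcal V_j$ lies in one of these balls. The balls $3B$ have bounded overlap and do not intersect $\omega(\mathcal U_i)$.

Let $G\in L_2(\Omega)^d$ vanish outside $\mathcal U_i$, and set $w:=D^*G$. If $v\in H^1_0(\Omega)$ vanishes outside $2B$, then $Dv=0$ on $\mathcal U_i$ by (16). Hence, $(\nabla w,\nabla v)=(G,Dv)=0$, and Lemma 13 applies with zero data. With (16) and (15), we obtain

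$$\|AG\|_{\mathcal V_j}^2=\sum_{T\in\mathcal V_j}\|Dw\|_T^2\lesssim2^{-j/2}\sum_B|\nabla w|_{B\cap\Omega}^2\lesssim\Big(\frac{2^{-j}}r\Big)^{1/2}\sum_B\|\nabla w\|_{3B\cap\Omega}^2\lesssim\Big(\frac{2^{-j}}r\Big)^{1/2}\|G\|^2.$$

This proves

$$\|1_{\mathcal V_j}A\,1_{\mathcal U_i}\|\lesssim\max\{R,2^{|j-i|}\}^{-1/4}\le R^{-1/8}\,2^{-|j-i|/8}. \tag{25}$$

Since $A$ is self-adjoint, (25) also holds for $j<i$. Schur's test gives $\|1_{\mathcal V}A1_{\mathcal U}\|\lesssim R^{-1/8}$.

● Now let $\varrho(\mathcal U,\mathcal V)>2R^2$ and $\mathcal W:=\{T\in\mathcal T:\varrho(T,\mathcal U)\le R\}$. Then $\varrho(\mathcal T\setminus\mathcal W,\mathcal U)>R$, and Lemma 12 (i) gives $\varrho(\mathcal W,\mathcal V)>R$. From

$$1_{\mathcal V}A^{m+1}1_{\mathcal U}=(1_{\mathcal V}A1_{\mathcal W})A^m1_{\mathcal U}+1_{\mathcal V}A(1_{\mathcal T\setminus\mathcal W}A^m1_{\mathcal U}),$$

we infer $\delta_{m+1}(2R^2)\le M^m\delta_1(R)+M\delta_m(R)$. The claim follows by induction on $m$. □

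*Proof of Proposition 15.* ● The kernel of $D$ is $V:=\mathcal S^k_0(\mathcal T)$. Each $v\in V^\perp$ is orthogonal to $Jv$, so that $\|\nabla v\|^2\le\|Dv\|^2\le M\|\nabla v\|^2$. Thus, $D^*D$ maps $V^\perp$ into itself, and its spectrum there lies in $[1,M]$. The polynomial

$$\pi_n(t):=\frac{1-(1-t/M)^n}t$$

satisfies $0\le\pi_n\le n$ on $[0,M]$. We have $e\in V^\perp$ and $De=Du$. Therefore, $e_n:=D^*\pi_n(A)Du=\pi_n(D^*D)D^*De$ satisfies

$$\|\nabla(e-e_n)\|\le(1-1/M)^n\|\nabla e\|. \tag{26}$$

● Let $b:=\sum_{T\in\mathcal U}b_T$ and $\zeta^2:=\sum_{T\in\mathcal U}\|\nabla b_T\|^2$. Then $(\nabla e,\nabla b)=\zeta^2$, and the bounded overlap of the patches gives $\|Db\|\lesssim\|\nabla b\|\lesssim\zeta$. By (16), $Db$ vanishes outside $\mathcal V:=\omega(\omega(\mathcal U))$. We write

$$\zeta^2=(\nabla(e-e_n),\nabla b)+(\pi_n(A)Du,Db)$$

and use (26) and (18) to see

$$\zeta\lesssim(1-1/M)^n\,\eta+\|\pi_n(A)Du\|_{\mathcal V}.$$

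For $R'\ge1$, let $\mathcal W:=\{T\in\mathcal T:\varrho(T,\mathcal V)\le R'\}\supseteq\mathcal U$. We split $Du$ into its parts on $\mathcal W$ and on $\mathcal T\setminus\mathcal W$. With the coefficients $a_{n,m}$ of $\pi_n$, this gives

$$\|\pi_n(A)Du\|_{\mathcal V}\le n\|Du\|_{\mathcal W}+\sum_{m<n}|a_{n,m}|\,\delta_m(R')\,\|Du\|.$$

Here, $\|Du\|_{\mathcal W}\lesssim\xi(\mathcal W)$ by (16), and $\|Du\|=\|De\|\lesssim\eta$. Since $\eta(\mathcal U)\lesssim\zeta+{\rm osc}(\mathcal U)$ by (18), we arrive at

$$\eta(\mathcal U)\lesssim\Big((1-1/M)^n+\sum_{m<n}|a_{n,m}|\,\delta_m(R')\Big)\eta+n\,\xi(\mathcal W). \tag{27}$$

The hidden constant is independent of $n\ge1$ and $R'$.

● We choose first $n$ and then, by Lemma 18, $R'$ so large that the factor in front of $\eta$ is as small as required. By Lemma 16, $\xi(\mathcal W)\lesssim\beta\big(\bigcup_{T\in\mathcal W}\mathcal Q_T\big)$. By Lemma 12 (i), all cubes in this union satisfy $\varrho(Q,\mathcal U)\lesssim R'$. Squaring (27) proves (23). □

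**5.3. Summability of the estimators.**

*Proof of Theorem 6.* By (R2), $g_m$ is a size function for $\mathcal T_m$. Since the functions $g_m$ decrease, so do the sets $\mathcal Q_m:=\mathcal Q(g_m)$. We apply Proposition 15 with $\mathcal U=\mathcal M_m$ and $\varepsilon=\theta/2$. Together with (8), this gives

$$\frac\theta2\,\eta_m^2\le C_\varepsilon\sum_{Q\in\mathcal Q_m,\ \varrho(Q,\mathcal M_m)\le R}\beta(Q)^2. \tag{28}$$

Fix a cube $Q$. A simplex $T$ with $\varrho(Q,T)\le R$ satisfies $h_Q/R\le h_T\le Rh_Q$ and $|x_T-x_Q|\le Rh_Q$. This range of sizes and positions is covered by finitely many pairs $(x,r)$ as in (R3), whose number depends only on $R$ and $d$. Hence, $Q$ occurs in (28) for at most $C(R,d)\,C_{\rm rep}$ indices $m$. We sum (28) over $m\ge\ell$ and use $\mathcal Q_m\subseteq\mathcal Q_\ell$ and Proposition 14 to obtain

$$S_\ell:=\sum_{m=\ell}^\infty\eta_m^2\le\frac{2C_\varepsilon C(R,d)\,C_{\rm rep}}\theta\,\beta(\mathcal Q_\ell)^2\le C\,\eta_\ell^2$$

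with a constant $C>1$. It follows that $S_{\ell+1}=S_\ell-\eta_\ell^2\le(1-1/C)S_\ell$. Therefore, $\eta_{\ell+n}^2\le S_{\ell+n}\le C(1-1/C)^n\eta_\ell^2$. □

## 6. Proof of Theorem 7 (Optimality Among All Shape-Regular Meshes)

As in [24], we bound $\#\mathcal M_m$ by exhibiting another set which satisfies (8). The analysis in [8] uses common refinements and common coarsenings of NVB meshes. These do not exist here, but intersections and unions of sets of cubes serve the same purpose. In this section, hidden constants may depend on all quantities listed in Theorem 7.

*Proof of Theorem 7.* Let $\mathcal Q_m:=\mathcal Q(g_m)$ and $\mathcal Q_\star:=\mathcal Q(g_{\mathcal T_\star})$. Let $R$ and $C_\varepsilon$ be given by Proposition 15 for $\varepsilon:=(1-\theta)/2$. Proposition 14 provides a constant $C_5$ with $\beta(\mathcal Q(g))^2\le C_5\eta^2$. Define $\nu>0$ by $2C_\varepsilon C_5\nu^2=\varepsilon$. By Theorem 6, there is $L\in\mathbb N$ with

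$$\eta_{m+L}\le\nu\,\eta_m\quad\text{for all }m\in\mathbb N_0.$$

Set $C_4:=\max\{1,C_2/\nu\}$ and suppose that $\eta_\ell>C_4\eta_\star$. We have to show $\#\mathcal T_\ell\lesssim\#\mathcal T_0+\#\mathcal T_\star$.

Let $m<\ell$. Since $\eta_\ell\le C_2\eta_m$, we have $\eta_\star\le\nu\eta_m$. Consider

$$\mathcal D_m:=\mathcal Q_m\setminus(\mathcal Q_{m+L}\cup\mathcal Q_\star)\qquad\text{and}\qquad\mathcal R_m:=\{T\in\mathcal T_m\,:\,\varrho(T,\mathcal D_m)\le R\}.$$

The cubes in $\mathcal D_m$ are resolved by $\mathcal T_\star$, and the algorithm resolves them during its next $L$ steps.

A cube $Q\in\mathcal Q_m$ with $\varrho(Q,\mathcal T_m\setminus\mathcal R_m)\le R$ cannot belong to $\mathcal D_m$. Hence, it lies in $\mathcal Q_{m+L}\cup\mathcal Q_\star$, and (23) gives

$$\eta_m(\mathcal T_m\setminus\mathcal R_m)^2\le\varepsilon\eta_m^2+C_\varepsilon C_5\big(\eta_{m+L}^2+\eta_\star^2\big)\le2\varepsilon\,\eta_m^2=(1-\theta)\eta_m^2.$$

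Thus, $\mathcal R_m$ satisfies (8). The minimality of $\mathcal M_m$ and Lemma 12 (ii) yield

$$\#\mathcal M_m\le C_{\rm mark}\#\mathcal R_m\lesssim\#\mathcal D_m.$$

Because the sets $\mathcal Q_m$ decrease, each cube belongs to at most $L$ of the sets $\mathcal Q_m\setminus\mathcal Q_{m+L}$. Moreover, $\mathcal D_m\subseteq\mathcal Q\setminus\mathcal Q_\star$. With (22), we conclude

$$\sum_{m=0}^{\ell-1}\#\mathcal M_m\lesssim L\,\#(\mathcal Q\setminus\mathcal Q_\star)\lesssim\#\mathcal T_\star.$$

Theorem 5 completes the proof. □

*Proof of Corollary 9.* Here, constants may also depend on $s$, $f$, $\mathcal T_0$, and the constants implied in (a)–(c).

Assume (a). If $\#\mathcal T_\ell>4C_3\#\mathcal T_0$, then (13) applies to all meshes with at most $N:=\lceil\#\mathcal T_\ell/(4C_3)\rceil$ elements. Hence, $\eta_\ell\le C_4E_N\lesssim(\#\mathcal T_\ell)^{-s}$. For the other $\ell$, use $\eta_\ell\le C_2\eta_0$. This proves (b).

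Assume (b), and let $\eta_\ell>0$. By (12), $\#\mathcal T_j\lesssim\eta_j^{-1/s}\lesssim q_{\rm lin}^{(\ell-j)/s}\eta_\ell^{-1/s}$ for $j\le\ell$. Summation gives (c). Clearly, (c) implies (b).

Finally, assume (b), and let $N\ge\#\mathcal T_0$. If $\#\mathcal T_\ell\le N$ for all $\ell$, then $E_N=0$ by (12). Otherwise, there is $\ell$ with $\#\mathcal T_\ell\le N<\#\mathcal T_{\ell+1}\le C_1\#\mathcal T_\ell$. Then $E_N\le\eta_\ell\lesssim N^{-s}$, which is (a). □

**Remark 19.** *Theorems 6–7 and Corollary 9 remain valid, for all $0<\theta<1$, if Algorithm 1 is driven by any indicators $\mu(T)$ with $\eta\lesssim\mu$ and $\mu(T)\lesssim\eta(\omega_T)$. Indeed, the estimator enters their proofs only through* (22) *and* (23)*. The first carries over because $\mu\simeq\eta$. The second follows from $\mu(\mathcal U)\lesssim\eta(\omega(\mathcal U))$ and Lemma 12* (i)*. For $k=1$, this covers the usual residual estimator without the last term in* (6)*, because then ${\rm osc}(T)\le h_T\|f\|_{\omega_T}$ is controlled by the volume residuals.*

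## 7. Proof of Theorem 8 (Admissibility of Delaunay Refinement and Remeshing)

For methods which only insert nodes, a part of Definition 2 holds automatically.

**Lemma 20.** *Suppose* (R1)*, that $\mathcal N_\ell\subseteq\mathcal N_{\ell+1}$ for all $\ell$, and that no simplex is marked in two different steps. Then* (R3) *and the lower bound in* (R2) *hold, with constants which depend only on $\Omega$ and $\gamma$.*

*Proof.* Let $x\in T\in\mathcal T_\ell$ and $T'\in\mathcal T_j$ with $j\le\ell$. Take two vertices of $T'$. They are nodes of $\mathcal T_\ell$. If both belong to $T$, Lemma 11 (ii) gives $h_{T'}\ge c_0h_T$. If one of them, say $z$, does not, the same lemma gives $c_0h_T\le|x-z|\le h_{T'}+|x-x_{T'}|$. Hence, $g_\ell(x)\ge c_0h_T$.

For (R3), fix $x$ and $r$, and collect the vertices of all marked simplices in question. They lie within distance $3r$ of $x$. Let $z\ne z'$ be two of them, belonging to $T\in\mathcal M_\ell$ and $T'\in\mathcal M_j$ with $j\le\ell$. Both are nodes of $\mathcal T_\ell$, so $|z-z'|\ge c_0h_T\ge c_0r$. The number of these vertices is therefore bounded. They span a bounded number of simplices, and each simplex is marked at most once. □

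For $d=2$, we need the following observation. Let two boundary edges $E,E'$ have the common endpoint $a$, and let $S\subseteq E$ consist of the points at distance $t\in[t_1,t_2]$ from $a$. Then

$$p\in E'\text{ encroaches }S\quad\Longrightarrow\quad a\text{ is a sharp corner and }t_1<|p-a|<t_2. \tag{29}$$

Indeed, apart from the endpoints of $S$, the disc with diameter $S$ lies in the open annulus $t_1<|x-a|<t_2$, and each of its points is seen from $a$ at an angle less than $\pi/2$ to $E$.

In particular, a mesh with (D) always exists. On each side of $\Omega$, place nodes at distances $0,t,2t,\dots$ from both ends, until a middle segment of length in $[t,3t)$ remains. For small $t$, encroachment could only occur between adjacent sides and within distance $\mathcal O(t)$ of their common corner. There, (29) excludes it.

*Proof of Theorem 8 (i).* ● We first note that interior nodes never encroach a segment. This is true for $\mathcal T_0$, and it is true for a circumcenter when it is inserted. It remains true when a segment is halved, since the discs of the halves lie in the disc of the segment.

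An inserted circumcenter lies in $\overline\Omega$, is not yet a node, and encroaches no segment. Hence, it lies in $\Omega$. Consequently, all segments arise from the boundary edges of $\mathcal T_0$ by repeated halving.

● By Lemma 11, there is a constant $K_0$ with $g_0(x)\le K_0|x-y|$ whenever $x$ and $y$ lie in disjoint subsimplices of $\mathcal T_0$. Since $\tau\sin\alpha>\sqrt2$, we can choose $K_1\ge\max\{3,K_0\}$ so large that

$$K:=\frac{3+\sqrt2K_1}{\sin\alpha}\qquad\text{satisfies}\qquad1+\frac K\tau\le K_1.$$

During the call with input $(\mathcal T_\ell,\mathcal M_\ell)$, write $g:=g_{\ell+1}$. This function only decreases from call to call, and $g\le g_0$. We prove three claims by a joint induction over all operations of all calls:

(A) Each triangle $T$ selected in step (iii) satisfies $g(c_T)\le K_1r_T$.

(B) Each halved segment $S$, with midpoint $z$ and length $2r$, satisfies $g(z)\le(3+\sqrt2K_1)\,r$.

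(C) Any two distinct nodes satisfy $\min\{g(p),g(p')\}\le K|p-p'|$.

Initially, (C) holds because $K\ge K_0$.

*Proof of* (A). If $T\in\mathcal M_\ell$, then $g(c_T)\le h_T+|c_T-x_T|\le3r_T$. Otherwise, the shortest edge of $T$ is shorter than $r_T/\tau$. By (C), one of its endpoints $p$ satisfies $g(p)\le Kr_T/\tau$. Hence, $g(c_T)\le g(p)+r_T\le K_1r_T$.

*Proof of* (B). Let $E\supseteq S$ be the boundary edge of $\mathcal T_0$. There are three cases.

**First case:** $S$ is halved in step (iii), because $c_T$ encroaches it. Then $|c_T-z|\le r$, and some endpoint of $S$ lies within distance $\sqrt2\,r$ of $c_T$. The open circumdisc of $T$ contains no node, so $r_T\le\sqrt2\,r$. With (A), we get

$$g(z)\le(1+\sqrt2K_1)\,r. \tag{30}$$

**Second case:** $S$ is encroached by a node $p$ on a boundary edge of $\mathcal T_0$ which is disjoint from $E$. Then $g(z)\le K_0|z-p|\le K_1r$, so that (30) holds again.

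**Third case:** $S$ is encroached by a node $p$ on a boundary edge $E'$ of $\mathcal T_0$ which shares an endpoint $a$ with $E$. By (29), $a$ is a sharp corner, so $E$ and $E'$ have equal length. Let $S'\subseteq E'$ be the mirror image of $S$. It is a dyadic subinterval of $E'$, and (29) shows that it contains the node $p$ in its interior. Hence, $S'$ has been halved earlier.

That earlier operation cannot belong to the third case. Since $a$ is the only sharp corner on $E'$, the segment $S$ would otherwise have been halved before $S'$. Therefore, the midpoint $z'$ of $S'$ satisfies (30). Now $|z-z'|\le|z-p|+|p-z'|\le2r$ gives (B).

*Proof of* (C). Let $p$ be an existing node. If the new node is $c_T$, then $|c_T-p|\ge r_T$, and (A) gives the claim. Let the new node be the midpoint $z$ of $S\subseteq E$. If $|z-p|\ge r\sin\alpha$, then (B) gives $g(z)\le K|z-p|$. Otherwise, $p$ encroaches $S$ and thus lies on a boundary edge $E'\ne E$ of $\mathcal T_0$. If $E'$ shared an endpoint $a$ with $E$, then $a$ would be a sharp corner, and $|z-p|\ge|z-a|\sin\alpha\ge r\sin\alpha$. Hence, $E'$ is disjoint from $E$, and $g(z)\le K_0|z-p|$. This completes the induction.

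● By (C), the nodes have mutual distance at least $\min g/K>0$. Each pass through step (iii) or through the loop in step (i) adds a node, so each call terminates. On termination, all angles are at least $\arcsin(1/(2\tau))$, which gives (R1). Applying (C) to two vertices of $T\in\mathcal T_{\ell+1}$, we get $g_{\ell+1}\le(K+1)h_T$ on $T$. Since also $g_0\le2h_T$ on $T\in\mathcal T_0$, the upper bound in (R2) holds.

Finally, nodes are never removed, and on termination the open circumdisc of each marked triangle contains a node. Hence, a marked triangle belongs to no later mesh. Lemma 20 gives (R3) and the lower bound in (R2). □

*Proof of Theorem 8 (ii).* All $\sigma_\ell$ are positive, $\lambda$-Lipschitz, and bounded by $\sigma_0$. Thus, the generator applies and gives (R1).

By (10), $\sigma_\ell$ is the minimum of $\sigma_0$ and of the functions $\frac12\sigma_j(x_T)+\lambda|x-x_T|$ with $T\in\mathcal M_j$ and $j<\ell$. Lemma 11 (iii) gives $\sigma_0\simeq g_0$ on $\overline\Omega$. Each of the other functions is equivalent to $h_T+|x-x_T|$, with constants which depend only on $C_{\rm gen}$ and $\lambda$. Taking minima, we get $\sigma_\ell\simeq g_\ell$ on $\overline\Omega$, uniformly in $\ell$. This proves (R2).

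For (R3), fix $x$ and $r$. Each marked element $T\in\mathcal M_\ell$ in question satisfies

$$r/C_{\rm gen}\le\sigma_\ell(x_T)\le2C_{\rm gen}\,r. \tag{31}$$

Split the closed ball of radius $r$ around $x$ into a bounded number of sets of diameter at most $r/(4C_{\rm gen})$. Suppose that two such elements $T\in\mathcal M_\ell$ and $T'\in\mathcal M_m$ with $m>\ell$ have their barycenters in the same set. Then

$$\sigma_m(x_{T'})\le\frac12\sigma_\ell(x_T)+\frac r{4C_{\rm gen}}\le\frac34\,\sigma_\ell(x_T).$$

In view of (31), each of the sets is therefore used in only a bounded number of steps. □

**Remark 21.** *NVB is admissible as well. If bisection of a marked element $T$ and the subsequent closure create an element $T'$, then*

$$h_T+\operatorname{dist}(T,T')\le C(\mathcal T_0)\,h_{T'}. \tag{32}$$

*For $d=2$ and arbitrary reference edges, this follows from* [14, Proposition 9 (i) and Lemma 18]*. For $d\ge2$ and compatible initial meshes, which exist for every $\Omega$, see* [25, Section 5 and Appendix A]*. Estimate* (32) *gives the upper bound in* (R2)*, and Lemma 20 gives the rest.*

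*The same estimate shows that quality mesh generators exist. Start from a fixed compatible mesh, and refine an element with $h_T>\min_T\sigma$ as long as there is one. By* (32) *and Lipschitz continuity, each created element $T'$ satisfies $\sigma\lesssim h_{T'}$ on $T'$. The initial elements do so because $\sigma\le\operatorname{diam}\Omega$. Hence, the process terminates with $h_T\simeq\sigma$ on all elements.*
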